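\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\Res}{\mathsf{Res}}
\newcommand{\Pl}{\mathsf{Pl}}
\newcommand{\Resp}{\mathsf{Resp}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\Div}{\mathsf{Div}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\HS}{\mathsf{HS}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\deq}{\coloneqq}
\newcommand{\mmid}{\,\|\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}

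\title{Marginal Stability of Glauber Dynamics in the Sherrington--Kirkpatrick Model via Fisher Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the states reached by Glauber dynamics in the Sherrington--Kirkpatrick model long before it mixes. A classical prediction in physics is that they solve the Thouless--Anderson--Palmer (TAP) equations and are \emph{marginally stable} throughout the spin glass phase. We prove this prediction at typical late times. From any initialization, at any temperature and external field, the time-averaged spins solve the TAP equations and satisfy Plefka's condition. From a uniform initialization, on and beyond the de Almeida--Thouless line, Plefka's condition holds with equality, and the correlation approaches its plateau no faster than $t^{-1/2}$ on average. The proof treats the dynamics as an algorithm that finds a measure of small relative Fisher information, and uses Gaussian smoothing of the couplings to identify the structure of that measure. We also show that first-order methods cannot find any strictly stable TAP solution whose magnetizations are not replica symmetric.
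\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

Where does a Markov chain go when it is run for a long time, but far too briefly to mix? The standard test case is the Sherrington--Kirkpatrick (SK) model~\cite{SK},
\[
\pi(x)\propto\exp\Bigl(\frac\beta2\ip{x}{Wx}+b\sum_{i=1}^N x_i\Bigr),\qquad x\in\{\pm1\}^N,
\]
where $\beta>0$, $b\in\R$, and $W$ is symmetric with zero diagonal and independent $\mathcal N(0,1/N)$ entries above it. For large $\beta$ and $b=0$, Glauber dynamics has exponentially large mixing time~\cite{Sel25}.

Physicists describe the metastable states of this model by their magnetizations $m\in[-1,1]^N$. Write $\|u\|_N^2\deq\frac1N\sum_iu_i^2$ and $h(m)\deq b\mathbf 1+\beta Wm$, and set
\[
\Res(m)\deq\bigl\|m-\tanh\bigl(h(m)-\beta^2(1-\|m\|_N^2)\,m\bigr)\bigr\|_N,\qquad
\Pl(m)\deq\frac{\beta^2}{N}\sum_{i=1}^N(1-m_i^2)^2 .
\]
A state should satisfy the TAP equations $\Res(m)=0$~\cite{TAP} and Plefka's condition $\Pl(m)\le1$~\cite{Ple}. It is \emph{marginally stable} if $\Pl(m)=1$.

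At high temperature the relevant state is replica symmetric. Its coordinates follow the law $\nu_q$ of $\tanh(b+\beta\sqrt q\,Z)$, where $Z\sim\mathcal N(0,1)$ and
\begin{equation}\label{eq:RS}
q=\E\tanh^2(b+\beta\sqrt q\,Z),\qquad \beta^2\,\E\sech^4(b+\beta\sqrt q\,Z)<1 .
\end{equation}
We call $(\beta,b)$ \emph{glassy} if no $q\in[0,1]$ satisfies~\eqref{eq:RS}. This is the region on and beyond the de Almeida--Thouless (AT) line~\cite{AT}. For $b=0$ it is $\beta\ge1$, because the Gaussian Poincar\'e inequality excludes $q>0$ in~\eqref{eq:RS}.

Marginal stability in the glassy region was first proposed for equilibrium states~\cite{TAP,BM79}. Sompolinsky and Zippelius~\cite{SZ} linked it to power-law relaxation, and it underlies the theory of the out-of-equilibrium dynamics of Cugliandolo and Kurchan~\cite{CK}; see also~\cite{Bir,MW}. According to this theory, the dynamics drives itself to a critical point, with no tuning of $\beta$ or $b$. This leads to the question:
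\begin{center}
\emph{Does Glauber dynamics from a random start reach marginally stable TAP states?}
\end{center}

On bounded time intervals, there are rigorous mean-field descriptions of several dynamics for the SK model~\cite{BG,Gru,DGPZ}. Their long-time behavior is a separate matter, whose difficulty is noted in~\cite{BDG}. The closest result we know is due to Huang and Sellke~\cite{HS}. They prove that Lipschitz and low-degree algorithms do not find local maxima of the SK energy whose local fields are bounded away from zero. They also prove that Langevin dynamics avoids strictly concave wells in \emph{spherical} models without external field. These obstructions do not say which states Glauber dynamics reaches at positive temperature.

We give a positive answer to the question in the entire glassy region.

\subsection{Contributions}

We build on the treatment of non-log-concave sampling by Chewi and Wibisono~\cite{CW}, and take two ideas from it. The first, which goes back to~\cite{BCESZ}, is that entropy dissipation bounds the relative Fisher information of a randomly chosen iterate, with no need for isoperimetry. The second is that a small Gaussian perturbation converts a divergence bound into a Fisher information bound. We apply the first idea to the spins and the second to the couplings $W$.

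Our first result holds for every initialization and every $(\beta,b)$. At a random late time, the time-averaged spins solve the TAP equations and satisfy Plefka's condition (Theorem~\ref{thm:tap}). In particular, $O(N)$ spin updates produce such a solution to any fixed accuracy (Corollary~\ref{cor:alg}).

Our main result is that from a uniform initialization, in the glassy region, Plefka's condition is saturated (Theorem~\ref{thm:main}). Two difficulties stand in the way.
\begin{enumerate}
\item At late times the configuration depends on $W$ in an unknown way, which obstructs Gaussian integration by parts. However, it carries only $O(N)$ bits about the roughly $N^2/2$ couplings. After smoothing, this is enough to integrate by parts uniformly over all configurations (Lemma~\ref{lem:ibp}).
\item The natural coupling of two Glauber chains gives no Lipschitz estimate, since disagreement on a fraction $\eps$ of the spins changes the fields by order $\sqrt\eps$. We use a gradient bound for the semigroup instead (Lemma~\ref{lem:grad}).
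\end{enumerate}

The inequality $\Pl\ge1$ comes from a converse result that applies to all first-order methods: any strictly stable TAP solution they find has replica symmetric magnetizations (Theorem~\ref{thm:converse}).

\subsection{An analogy with optimization}

The TAP equations describe the critical points of a free energy on $[-1,1]^N$. Theorem~\ref{thm:tap} thus turns first-order stationarity in the space of measures into first-order stationarity for a finite-dimensional objective. Plefka's condition plays the part of a second-order condition. For example, it excludes the trivial critical point $m=0$ when $b=0$ and $\beta>1$. The gap in the bulk spectrum of the Hessian closes when $\Pl(m)=1$~\cite{BM79,Ple}, so Theorem~\ref{thm:main} is an exact instance of the principle that noisy local algorithms end in flat optima.

\subsection{Additional related work}

Small entropy dissipation was used for discrete chains in~\cite{LMRRW}, under the name of local stationarity. That it controls violations of the fluctuation-dissipation relation was observed in physics in~\cite{CDK}. For spherical models, long-time results are available at high temperature~\cite{DGM} and in the zero-temperature limit~\cite{Sel24}.

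For the Gibbs measure, Chatterjee~\cite{Cha} derived the TAP equations at high temperature by Stein's method, showing that the local field is a mixture of two Gaussians. We find the same mixture out of equilibrium. For static results at low temperature see~\cite{AJ,CPS,Pei}. Message passing constructs TAP solutions above the AT line~\cite{Bol}, and at low temperature when the Parisi measure has no overlap gap~\cite{Mon}.

\section{A review of Glauber dynamics}\label{sec:review}

Our conventions are collected in Appendix~\ref{app:not}. We work on the event $\|W\|_\op\le3$, whose complement has exponentially small probability.

Let $\tau(x)\deq\tanh h(x)$. Glauber dynamics $(X_t)_{t\ge0}$ resamples each spin at rate one, with conditional mean $\tau_i(X_t)$. Equivalently, spin $i$ flips at rate $w_i\deq(1-x_i\tau_i)/2$. The semigroup $P_t$ has generator
\[
\cL f=\sum_i(\tau_i-x_i)\,\partial_if,\qquad \partial_if\deq\tfrac12\bigl(f|_{x_i=1}-f|_{x_i=-1}\bigr).
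\]

\subsection{Entropy dissipation}

We use the following discrete relative Fisher information:
\[
\FI(\rho\mmid\pi)\deq\sum_i\E_\rho\bigl[(\E_\rho[x_i\mid x_{-i}]-\tau_i(x))^2\bigr].
\]
Let $\rho_t$ be the law of $X_t$ given $W$. The dissipation $-\frac{\d}{\d t}\KL(\rho_t\mmid\pi)$ is the sum over $i$ of the expected symmetrized KL divergence between the conditional laws of $x_i$ under $\rho_t$ and $\pi$. By Pinsker's inequality it is at least $\FI(\rho_t\mmid\pi)$. Since $\KL(\rho_0\mmid\pi)\le-\log\min\pi\le CN$, for every $s\ge0$,
\begin{equation}\label{eq:budget}
\frac1T\int_s^{s+T}\FI(\rho_t\mmid\pi)\,\d t\le\frac{CN}{T}.
\end{equation}

\subsection{Replicas and the score martingale}

Under $\E_x$, the matrix $W$ is fixed and $X=X^1$, $X'=X^2$ are independent copies of the dynamics started at $x$, called replicas. For any functional $Y$ of one replica, put $\delta Y\deq Y-Y'$. An \emph{elementary vector} has coordinates
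\[
u_i=\prod_{l=1}^k\varphi_l\bigl(X^{r_l}_{t_l,i},\,h_i(X^{r_l}_{t_l})\bigr),
\]
where the $\varphi_l$ and all their derivatives in $h$ are bounded, and $k,r_l,t_l,\varphi_l$ do not depend on $N$. Define
\[
M_{t,i}\deq\sum_{\text{flips of $i$ at times }s\le t}\bigl(X_{s,i}-\tau_i(X_s)\bigr)+\frac12\int_0^tX_{s,i}\bigl(1-\tau_i(X_s)^2\bigr)\,\d s .
\]
If the field at site $i$ is perturbed in the direction $\theta(s)$, the derivative of the log-likelihood of the path is $\int\theta\,\d M_{\cdot,i}$. The $M_{\cdot,i}$ are orthogonal martingales, with $\d\langle M_{\cdot,i}\rangle_t=\frac12(1-\tau_i^2)(1+X_{t,i}\tau_i)\,\d t\le\d t$.

\subsection{Limit states}

Let $T_N\to\infty$, and let $J$ be uniform on $[0,T_N]$ and independent of everything else. Let $\Lambda_N$ be the empirical law, over the sites $i$, of the trajectories
\[
\bigl(X_{J+t,i},\,h_i(X_{J+t})\bigr)_{t\in\mathbb Q_+}.
\]
The random measures $\Lambda_N$ are tight, because $\|h(x)\|_N\le|b|+3\beta$. A \emph{limit state} is any subsequential limit $\Lambda$ in distribution. We write $(\sigma_t,h_t)$ for the coordinate process, extended to real times by $L^2$ continuity, and $\bE$ for expectation under $\Lambda$.

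When $\Lambda$ is stationary, let $\cI$ be its invariant $\sigma$-field and define, with limits in $L^2$,
\[
m\deq\lim_{\ell\to\infty}\frac1\ell\int_0^\ell\sigma_t\,\d t,\quad
\bar h\deq\lim_{\ell\to\infty}\frac1\ell\int_0^\ell h_t\,\d t,\quad
q\deq\bE m^2,\quad c(t)\deq\bE[\sigma_0\sigma_t].
\]
Here $q$ is the dynamical Edwards--Anderson parameter, that is, the plateau of the correlation $c$.

\section{Guarantees from an arbitrary initialization}

\subsection{TAP equations and Plefka's condition}

Theorem~\ref{thm:tap} and Corollary~\ref{cor:alg} are proved in Appendices~\ref{app:tap} and~\ref{app:cor}.

\begin{theorem}\label{thm:tap}
Let $\beta>0$, $b\in\R$ and $T_N\to\infty$. Let $X_0$ be arbitrary, possibly depending on $W$. Then every limit state is almost surely stationary and has the following properties.
\begin{enumerate}
\item \textbf{TAP equations:} $m=\tanh\bigl(\bar h-\beta^2(1-q)\,m\bigr)$.
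\item \textbf{Plefka's condition:} $\beta^2\,\bE(1-m^2)^2\le1$.
\item \textbf{Slow relaxation:} if $\beta^2\,\bE(1-m^2)^2=1$, then
\begin{equation}\label{eq:slow}
\liminf_{z\downarrow0}\ \sqrt z\int_0^\infty e^{-zt}\,(c(t)-q)\,\d t\ \ge\ \frac1{2\beta^2}.
\end{equation}
\end{enumerate}
\end{theorem}

The bound~\eqref{eq:slow} rules out $c(t)-q=o(t^{-1/2})$. The first two properties have an algorithmic form.

\begin{corollary}\label{cor:alg}
For every $\beta,b$ and $\eps>0$, there are $T,L,N_0$ with the following property. Let $N\ge N_0$, let $X_0$ be arbitrary, and let $J$ be uniform on $[0,T]$. With probability at least $1-\eps$, one of the vectors $m^\ell\deq\frac1\ell\int_J^{J+\ell}X_t\,\d t$, $\ell=1,\dots,L$, has $\Res(m^\ell)\le\eps$ and $\Pl(m^\ell)\le1+\eps$.
\end{corollary}

\subsection{Proof outline of Theorem~\ref{thm:tap}}

The bound~\eqref{eq:budget} yields stationarity and a fluctuation-dissipation relation, as we show in Appendix~\ref{app:fdt}.

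\begin{lemma}\label{lem:fdt}
Let $u,v$ be elementary vectors and $s\ge0$. Evaluated at $x=X_J$, the following quantities tend to zero in probability:
\begin{enumerate}
\item $P_sg(x)-g(x)$, where $g(x)\deq\E_x\ip uv_N$;
\item $\E_x\ip{Bu}{X_s-X_0-M_s}_N$ for $B\in\{I,W\}$, if $u$ involves only the first replica at times at least $s$.
\end{enumerate}
\end{lemma}

\subsubsection{Key lemma: Integration by parts from every configuration}

Fix a horizon $T$. Let $U_i$ be a functional of the spin and field trajectories of site $i$ in the two replicas. For $\theta=(\theta^1,\theta^2)$, let $DU_i[\theta]$ be its derivative when the field trajectories are shifted by $\theta$ and the spins are held fixed. Set
\begin{gather*}
\cD U_i[\theta]\deq DU_i[\theta]+U_i\sum_{r=1}^2\int_0^T\theta^r\,\d M^r_{\cdot,i},\\
\Resp_U[\theta]\deq\frac1N\sum_i\E_x\,\cD U_i[\theta],\qquad k_U^r(s)\deq\E_x\ip{X^r_s}{U}_N .
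\end{gather*}
Thus $\Resp_U$ is the average response of $U_i$ to a field applied at its own site. The proof of the next lemma is in Appendix~\ref{app:ibp}.

\begin{lemma}\label{lem:ibp}
Fix $s,t\le T$ and a function $\varphi$ that is bounded with bounded derivatives. Let $V$ be $M_t$ or $\delta X_t$. Let $U$ be $\operatorname{diag}(a)$ times one of the vectors $\varphi(X_s,h(X_s))$, $\delta X_s$, $\delta h(X_s)$, $\delta M_s$. Then, in probability over $W$,
\[
\sup_{x\in\{\pm1\}^N}\ \sup_{a\in[-1,1]^N}\ \bigl|\E_x\ip U{WV}_N-\beta\,\Resp_U[k_V]-\beta\,\Resp_V[k_U]\bigr|\to0 .
\]
The responses of $M_t$ and of $\operatorname{diag}(a)\,\delta M_s$ vanish identically.
\end{lemma}

\subsubsection{Applying the key lemma}

The choice $V=M_t$, combined with Lemma~\ref{lem:fdt}, gives a Stein identity for the local field, and hence the TAP equations. The choice $V=\delta X_t$ isolates a cavity field with the same covariance as $\delta X$. At low frequency, a spin responds to this field with gain $\beta(1-m^2)$. The fluctuations that it induces cannot exceed the total fluctuations, and this is Plefka's condition.

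\section{Guarantees from a random initialization}

\subsection{Main result}

We now take $N\to\infty$ before the time goes to infinity. This is expressed by letting $T_N$ grow slowly. The proof is in Appendix~\ref{app:main}.

\begin{theorem}\label{thm:main}
Let $X_0$ be uniform and independent of $W$. For every $(\beta,b)$ there is a sequence $T_N^*\to\infty$ with the following property. If $T_N\to\infty$ and $T_N\le T_N^*$, then almost surely a limit state either satisfies
\begin{equation}\label{eq:marginal}
\beta^2\,\bE(1-m^2)^2=1,
\end{equation}
or has $m\sim\nu_q$ with $q$ satisfying~\eqref{eq:RS}. In particular, if $(\beta,b)$ is glassy, then~\eqref{eq:marginal} and~\eqref{eq:slow} hold almost surely.
\end{theorem}

For $b=0$, this locates the dynamical transition. If $\beta\le1$, then $q=0$. If $\beta>1$, then~\eqref{eq:marginal} and Jensen's inequality give $q\ge1-1/\beta$.

\subsection{A converse for first-order methods}

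Following~\cite{CMW}, a \emph{first-order method} computes vectors
\[
u^k=f_k(\xi,Wu^1,\dots,Wu^{k-1}),\qquad k=1,\dots,n.
\]
The $f_k$ act coordinatewise and have bounded derivatives of all positive orders, and the seeds $\xi_1,\dots,\xi_N$ are i.i.d.\ standard Gaussian vectors of fixed dimension. Neither $n$ nor the $f_k$ depend on $N$. Empirical laws of the iterates have deterministic limits (Appendix~\ref{app:se}). The following is proved in Appendix~\ref{app:converse}.

\begin{theorem}\label{thm:converse}
For every $\beta>0$ and $\gamma\in(0,1)$, there are $C_0,\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$. Suppose that a first-order method outputs $u^n\in[-1,1]^N$ with
\[
\lim_N\Res(u^n)\le\eps,\qquad\lim_N\Pl(u^n)\le1-\gamma,\qquad\lim_N\|u^n\|_N^2=q .
\]
Then the limiting empirical law of $u^n$ is within $W_2$ distance $C_0\sqrt\eps$ of $\nu_q$.
\end{theorem}

The constants do not depend on the number of iterations. By compactness, first-order methods cannot find strictly stable TAP solutions to arbitrary accuracy in the glassy region. This is sharp, since Bolthausen's iteration finds one above the AT line~\cite{Bol}.

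Theorem~\ref{thm:main} follows from Theorems~\ref{thm:tap} and~\ref{thm:converse} through the next lemma, proved in Appendix~\ref{app:approx}.

\begin{lemma}\label{lem:approx}
Let $X_0$ be uniform and independent of $W$, and fix $t_1,\dots,t_k\ge0$ and $\eps>0$. Some first-order method computes $Y_1,\dots,Y_k\in[-1,1]^N$ such that, with probability tending to one, the empirical laws of $(X_{t_l},h(X_{t_l}))_{l\le k}$ and $(Y_l,h(Y_l))_{l\le k}$ are within $\eps$ in the bounded Lipschitz metric.
\end{lemma}

\section{Conclusion}

We showed that small Fisher information, together with the randomness of the couplings, places Glauber dynamics in TAP states that satisfy Plefka's condition. From a random start, these states are marginal throughout the glassy region.

Our statements concern a uniformly random time and hold for every subsequential limit. We do not prove that the limit is unique, and we do not identify its energy, which~\cite{CK} predicts to be the equilibrium one. Above the AT line with $b\ne0$, we have not excluded the marginal alternative in Theorem~\ref{thm:main}. It also remains open whether marginality persists up to times polynomial in $N$.

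\appendix

\section{Notation and definitions}\label{app:not}

We write $|\cdot|$ for the Euclidean norm and $\ip uv_N\deq\ip uv/N$. Scalar functions act on vectors coordinatewise. For $f$ on the cube, $\nabla f\deq(\partial_if)_i$, and $x^{\oplus i}$ is $x$ with spin $i$ flipped. Note that $\tau_i$, $\partial_if$ and $f-x_i\partial_if$ do not depend on $x_i$. Constants $C$ may depend on $\beta$, $b$ and the fixed times and test functions. They are uniform in $N$, in $\|W\|_\op\le3$, in the starting point, and in the weights $a\in[-1,1]^N$.

\subsection{State evolution}\label{app:se}

We use the state evolution theorem of~\cite{Bol,BaM} in its form for several matrices, the master theorem of~\cite{Yang,GY}.

Let $W^{(1)},\dots,W^{(p)}$ be independent copies of $W$, and allow $f_k$ to depend on all $W^{(\alpha)}u^l$ with $l<k$. Define scalar random variables recursively by
\[
u_k=f_k\bigl(\xi,(Z^\alpha_l+O^\alpha_l)_{l<k,\,\alpha\le p}\bigr),\qquad O_k^\alpha=\sum_{l<k}\E\Bigl[\frac{\partial u_k}{\partial Z_l^\alpha}\Bigr]u_l .
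\]
Here $\xi,Z^1,\dots,Z^p$ are independent, and $Z^\alpha$ is centered Gaussian with $\E Z_k^\alpha Z_l^\alpha=\E u_ku_l$. Then the empirical law of $(u^k,W^{(\alpha)}u^k)_{k,\alpha}$ converges in $W_2$, in probability, to the law of $(u_k,Z^\alpha_k+O_k^\alpha)_{k,\alpha}$.

The cited theorem is stated for matrices $G$ with i.i.d.\ entries and their transposes. It applies because $W$ equals $(G+G^\top)/\sqrt2$ up to a diagonal matrix of vanishing norm.

\section{Helper results}

\subsection{A gradient bound}

The first lemma follows the Bakry--\'Emery method.

\begin{lemma}\label{lem:grad}
For every $f$ and $t\ge0$, we have $|\nabla P_tf|^2\le e^{Ct}P_t|\nabla f|^2$ with $C=C(\beta)$.
\end{lemma}
\begin{proof}
The product rule $\partial_i(gk)=g\,\partial_ik+(\partial_ig)\,k(x^{\oplus i})$ gives
\[
\partial_i\cL f-\cL\partial_if=-\partial_if+\sum_j\partial_i\tau_j\,(\partial_jf-2x_i\,\partial_i\partial_jf).
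\]
We have $\partial_i\tau_j=\beta W_{ij}\sech^2h_j+O(W_{ij}^2)$ and $\sum_jW_{ij}^2\le9$. So the matrix $(\partial_i\tau_j)$ has operator norm at most $C$. Also $|\partial_i\tau_j|\le C|W_{ij}|\sech^2h_j\le4C|W_{ij}|\,w_j$, since $\log\sech^2$ is Lipschitz.

Let $S^2\deq\sum_{i,j}w_j(\partial_i\partial_jf)^2$, so that $\cL|\nabla f|^2-2\ip{\nabla f}{\cL\nabla f}=4S^2$. By Cauchy--Schwarz,
\[
\cL|\nabla f|^2-2\ip{\nabla f}{\nabla\cL f}\ge4S^2-C|\nabla f|^2-C|\nabla f|\,S\ge-C'|\nabla f|^2 .
\]
Hence $s\mapsto e^{C's}P_s|\nabla P_{t-s}f|^2$ is nondecreasing.
\end{proof}

\subsection{Observables at several times}

Let $F$ be a function of $k$ configurations. For a nonempty set of its arguments, form the tensor of mixed derivatives with one discrete derivative in each of them. Let $[F]$ be the largest Hilbert--Schmidt norm of these tensors, over all such sets and all points.

\begin{lemma}\label{lem:multi}
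Let $F(X)\deq F(X^{r_1}_{t_1},\dots,X^{r_k}_{t_k})$ with all $t_l\le T$.
\begin{enumerate}
\item $|\nabla_x\E_xF(X)|\le C[F]$, and $\E_x|F(X)-\E_xF(X)|^p\le C_p[F]^p$ for every $p\ge2$.
\item Let $\tilde X^1,\tilde X^2$ be independent and start at $x$, and let spin $i$ of $\tilde X^r$ flip at rate $(1-\tilde X^r_{s,i}\tilde\tau^r_{s,i})/2$ for an adapted process $\tilde\tau^r$ in $[-1,1]^N$. Then
\[
|\E_xF(\tilde X)-\E_xF(X)|\le C[F]\sum_r\int_0^T\E_x|\tilde\tau_s^r-\tau(\tilde X^r_s)|\,\d s .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Two operations increase $[F]$ by at most a constant factor. One is to apply $P_t$ in a single argument; use Lemma~\ref{lem:grad} if that argument is differentiated, and Jensen's inequality otherwise. The other is to identify two arguments, since
\[
\partial_i[G(y,y)]=\bigl(\partial_i^{(1)}G+\partial_i^{(2)}G-2y_i\,\partial_i^{(1)}\partial_i^{(2)}G\bigr)(y,y).
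\]
The function $x\mapsto\E_xF(X)$ is obtained by finitely many such operations, which gives the gradient bound.

Reveal the replicas one after the other. For the same reason, the conditional expectation of $F(X)$ is a function of the recorded configurations and the current one, with gradient at most $C[F]$ in the latter. This martingale has jumps at most $C[F]$ and predictable variation at most $C[F]^2$, so Burkholder's inequality gives the moment bound. Evaluated along $\tilde X$, the same function has drift equal to the inner product of its gradient with $\tilde\tau-\tau$. This proves the second claim.
\end{proof}

Call a random vector \emph{regular} if it can be approximated to any accuracy, in the norm $(\E_x\|\cdot\|_N^2)^{1/2}$ and uniformly in $(N,W,x,a)$, by a fixed finite sum of vectors $Bu$. Here $u$ is elementary, and $B$ is a product of factors $W$ and $\operatorname{diag}(a)$.

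\begin{lemma}\label{lem:reg}
The vectors $X_t$, $h(X_t)$ and $M_t$ are regular. For regular $U,V$, put $g(x)\deq\E_x\ip UV_N$. The following hold uniformly in $(W,x,a)$.
\begin{enumerate}
\item $\E_x|\ip UV_N-g(x)|\to0$.
\item $g(x)$ has a modulus of continuity in $W$, for the operator norm, that is independent of $N$.
\item For every $\eps>0$, $g$ is within $\eps$ of a bounded function with gradient $O_\eps(N^{-1/2})$.
\end{enumerate}
For elementary $u,v$, we have $[u_i]\le C$ and $[\ip uv_N]\le CN^{-1/2}$.
\end{lemma}
\begin{proof}
As in Lemma~\ref{lem:grad}, the discrete Jacobian of $x\mapsto(\varphi(x_i,h_i(x)))_i$ has bounded operator norm. Give each factor of $u$ and of $v$ its own argument. Then $[u_i]\le C$.

Each derivative tensor of $F\deq\ip u{Bv}_N$ has the form $N^{-1}Q_u^\top BQ_v$. Row $i$ of $Q_u$ is the tensor product of the gradients of the differentiated factors of $u_i$, times the remaining factors. Both $Q_u$ and $Q_v$ have Hilbert--Schmidt norm $O(\sqrt N)$. At least one of them contains a differentiated factor, and that one has bounded operator norm. Indeed, its Gram matrix is the entrywise product of a matrix of bounded norm and positive semidefinite matrices with bounded diagonal. Hence $[F]\le CN^{-1/2}$.

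For this $F$, the three claims follow from Lemma~\ref{lem:multi}, since replacing $W$ by $W'$ changes $\tau$ by at most $\beta\|W-W'\|_\op\sqrt N$ and changes $F$ by at most $C\|W-W'\|_\op$. They extend to regular vectors by approximation.

It remains to treat $M_t$. The sum of $X_{s,i}$ over the flips of $i$ is $(X_{t,i}-X_{0,i})/2$. On a grid $(s_l)$ of mesh $\Delta$, replace the sum of $\tau_i$ over the flips by $\frac12\sum_l\tau_i(X_{s_l})(1-X_{s_l,i}X_{s_{l+1},i})$, and replace the integral by a Riemann sum. A site flips twice in some grid interval with probability $O(\Delta)$, and $\E_x\|\tau(X_s)-\tau(X_{s_l})\|_N^2\le C\Delta$ for $s\in[s_l,s_{l+1}]$. So the error is $O(\sqrt\Delta)$ in $L^1$, on average over sites. It is also bounded by $C(1+\text{number of flips})$, so it tends to zero in $L^2$.
\end{proof}

\section{Proofs for an arbitrary initialization}

\subsection{Proof of Lemma~\ref{lem:fdt}}\label{app:fdt}

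Condition on $W$. Suppose that $|\Psi|,|\nabla\Psi|\le C$, and that $G$ is a vector field with $\|G\|_N\le C$ whose coordinate $G_i$ does not depend on $x_i$. Then for every $r\ge0$,
\begin{equation}\label{eq:weighted}
\E\bigl[\bigl(\Psi\,\ip{x-\tau}{G}_N\bigr)(X_{J+r})\bigr]=O(T_N^{-1/2}+N^{-1/2}).
\end{equation}
To see this, replace $\Psi$ by $\Psi-x_i\partial_i\Psi$ in the $i$-th summand, at total cost $O(N^{-1/2})$. Then condition on $x_{-i}$, and use Cauchy--Schwarz and~\eqref{eq:budget}.

\paragraph{Stationarity.} Let $g$ be any bounded function with gradient $O(N^{-1/2})$. Then
\[
\Psi\deq P_sg-g=-\Bigl\langle x-\tau,\;N\nabla\int_0^sP_rg\,\d r\Bigr\rangle_N .
\]
Lemma~\ref{lem:grad} and~\eqref{eq:weighted} give $\E\Psi(X_J)^2\to0$. By Lemmas~\ref{lem:multi} and~\ref{lem:reg}, this proves the first claim. With the variance bound of Lemma~\ref{lem:multi}, it also gives
\begin{equation}\label{eq:frozen}
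\E\bigl(g(X_{J+s})-g(X_J)\bigr)^2\to0 .
\end{equation}

\paragraph{Fluctuation-dissipation relation.} Let $e(x)$ be the quantity in the second claim, and let $\Phi_r(x)\deq\E[Bu\mid X_r=x]$ for $r\le s$. The process $X-M$ has compensator with rate $\tau-x$, and its $j$-th coordinate jumps by $\tau_j-x_j$ when spin $j$ flips. Since $\Phi_r(X_r)$ is a martingale and $-2x_jw_j=\tau_j-x_j$,
\[
e(x)=-\int_0^s\E_x\bigl[\ip{x-\tau}{G_r}_N(X_r)\bigr]\,\d r,\qquad G_{r,j}\deq\Phi_{r,j}+(\tau_j-x_j)\,\partial_j\Phi_{r,j}.
\]
The function $G_{r,j}$ does not depend on $x_j$. Since $[u_i]\le C$, the Jacobian of $\Phi_r$ has Hilbert--Schmidt norm $O(\sqrt N)$. Therefore $\|G_r\|_N\le C$.

Let $\tilde e$ be an $\eps$-approximation of $e$ from Lemma~\ref{lem:reg}(3). Insert the last display into $\E[\tilde e(X_J)\,e(X_J)]$, and use~\eqref{eq:frozen} to replace $\tilde e(X_J)$ by $\tilde e(X_{J+r})$. The result tends to zero by~\eqref{eq:weighted}. Hence $\limsup_N\E\,e(X_J)^2\le C\eps$, and $\eps$ is arbitrary.\qed

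\subsection{Proof of Lemma~\ref{lem:ibp}}\label{app:ibp}

For deterministic $\theta$, differentiating the definition of $M$ gives
\[
\E_xDM_{t,i}[\theta]=-\E_x\int_0^t\theta^1\,(1-\tau_i^2)(w_i+X_{s,i}\tau_i)\,\d s=-\E_x\int_0^t\theta^1\,\d\langle M_{\cdot,i}\rangle .
\]
This cancels the other term of $\E_x\cD M_{t,i}[\theta]$, which proves the last assertion.

Let $\Err_\iota(W)$ be the expression inside the absolute value, where $\iota=(x,a)$. It is linear in $a$, so it suffices to bound $\max_\iota\Err_\iota$ over the $4^N$ indices with $a\in\{\pm1\}^N$. All moments of $U_i$ and $V_i$ are bounded; for $\delta h$ this follows from Lemma~\ref{lem:multi}. The total variation of $M_{\cdot,i}$ is at most $T$ plus twice the number of flips. Hence
\begin{equation}\label{eq:Xi}
|\cD U_i[\theta]|+|\cD V_i[\theta]|\le\Xi_i\,\|\theta\|_\infty
\end{equation}
pathwise, where $\Xi_i$ has bounded moments.

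\paragraph{Step 1: Continuity.} The functions $k_U,k_V$ are uniformly $\frac12$-H\"older in time. By~\eqref{eq:Xi}, we can replace them by step functions on a fixed grid at arbitrarily small cost. The response to a step function is either zero or a linear combination of expected inner products of regular vectors. By Lemma~\ref{lem:reg}, $\Err_\iota$ has a modulus of continuity $\omega$ on $\{\|W\|_\op\le3\}$ that is independent of $\iota$ and $N$.

\paragraph{Step 2: The error is a Gaussian divergence.} Let $K_\iota(W)\deq\E_x[UV^\top]$. For $i\ne j$, the variable $W_{ij}=W_{ji}$ enters only through the fields $h_i$ and $h_j$, with derivatives $\beta x_j$ and $\beta x_i$. Differentiating the functionals and the likelihood of the paths gives
\[
\frac{\partial K_{\iota,ij}}{\partial W_{ij}}=\beta\,\E_x\bigl[V_j\,\cD U_i[X_{\cdot,j}]+U_i\,\cD V_j[X_{\cdot,i}]\bigr].
\]
Define
\[
\Div_\iota(W)\deq\frac1N\sum_{i\ne j}\Bigl(W_{ij}K_{\iota,ij}-\frac1N\frac{\partial K_{\iota,ij}}{\partial W_{ij}}\Bigr).
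\]
Up to diagonal terms of size $O(1/N)$, this is $\Err_\iota$ with $k_U^r(s)$ and $k_V^r(s)$ replaced by the random functions $\ip{X^r_s}U_N$ and $\ip{X^r_s}V_N$.

These random functions concentrate at grid times by Lemma~\ref{lem:reg}. Within a grid interval, $\|X_s-X_{s'}\|_N^2$ is at most $4/N$ times the number of updates in it. So they concentrate uniformly in time, in $L^2$. By~\eqref{eq:Xi}, $\Div_\iota=\Err_\iota+o(1)$, uniformly in $\iota$ and in $\|W\|_\op\le3$.

The vector $V$ has mean zero and covariance at most $CI$. For $M_t$ this is orthogonality, and for $\delta X_t$ it is Lemma~\ref{lem:multi} applied to linear functions. Therefore
\begin{equation}\label{eq:K}
\|K_\iota\|_\HS^2=\sum_i|\E_x[U_iV]|^2\le C\sum_i\E_xU_i^2\le CN .
\end{equation}

\paragraph{Step 3: Smoothing.} Let $\iota=\iota(W)$ maximize $\Err_\iota(W)$. Fix $\lambda\in(0,1)$, let $\tilde W$ be an independent copy of $W$, and put
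\[
W'\deq\sqrt{1-\lambda}\,W+\sqrt\lambda\,\tilde W,\qquad W^\perp\deq\sqrt\lambda\,W-\sqrt{1-\lambda}\,\tilde W .
\]
These are independent copies of $W$. Since $\iota$ does not depend on $\tilde W$, we may integrate by parts in $\tilde W$:
\[
\E\,\Div_\iota(W')=\frac1N\,\E\bigl\langle W'-\lambda^{-1/2}\tilde W,\,K_\iota(W')\bigr\rangle=\frac1N\sqrt{\frac{1-\lambda}\lambda}\ \E\bigl\langle W^\perp,K_\iota(W')\bigr\rangle .
\]
Given $W'$ with $\|W'\|_\op\le3$, the last inner product is at most the maximum of $4^N$ centered Gaussians, whose variances are bounded by~\eqref{eq:K}. Its expectation is thus $O(\sqrt N)$.

The event that one of $W,\tilde W,W'$ has norm above $3$ contributes $o(1)$ throughout, because all our quantities are polynomially bounded in $N$ and these norms. Off this event, $\|W-W'\|_\op\le6\sqrt\lambda$. We conclude that
\[
\E\max_\iota\Err_\iota(W)\le\omega(6\sqrt\lambda)+\frac C{\sqrt{\lambda N}}+o(1).
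\]
Let $N\to\infty$, and then $\lambda\to0$.\qed

\subsection{Proof of Theorem~\ref{thm:tap}}\label{app:tap}

\paragraph{Step 1: Reduction to a deterministic sequence.} Consider the countably many tests in Lemmas~\ref{lem:fdt} and~\ref{lem:ibp} with rational times and factors $\sigma^e\cos(\lambda h)$, $\sigma^e\sin(\lambda h)$, where $e\in\{0,1\}$ and $\lambda\in\mathbb Q$. Their errors tend to zero in probability. By Lemma~\ref{lem:reg}, $\Lambda_N$ has the same limit as $\E[\Lambda_N\mid W,X_J]$. Skorokhod's representation theorem makes all of these convergences almost sure.

It therefore suffices to consider a deterministic sequence $(W,x)$ along which all errors vanish and the law under $\E_x$ of the trajectory of a uniform site converges to $\Lambda$. By Lemma~\ref{lem:fdt}(1), $\Lambda$ is stationary.

Pass to a subsequence along which the trajectories of spin, field and martingale in both replicas converge jointly in law, to $(\sigma,h,M)$ and $(\sigma',h',M')$. We keep the notation $\bE$. The expectations used below converge, because $h$ is bounded in $L^2$, while $M$ and $\delta h$ are bounded in every $L^p$. All processes are $L^2$ continuous, so identities extend from rational to real times. Since $\sigma_s\ne\sigma_t$ with probability at most $|t-s|$, the map $s\mapsto\bE[Y\sigma_s]$ is Lipschitz for bounded $Y$.

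\paragraph{Step 2: Invariant weights.} Let $A$ be bounded and $\cI$-measurable. Choose a linear combination $\tilde A$ of our elementary functionals, with times at most some integer $\ell$, such that $\|\tilde A-A\|_{L^2}\le\eps$. By stationarity, every time shift $\tilde A^{(t)}$ is also within $\eps$ of $A$.

At finite $N$, let $\tilde A_i$ be this functional at site $i$, and let
\[
g(x)\deq\frac1N\sum_i\Var_x\tilde A_i=\frac12\,\E_x\|\delta\tilde A\|_N^2 .
\]
The vector $\tilde A$ is determined by the path up to time $\ell$. By Lemma~\ref{lem:fdt}(1) and the Markov property,
\[
g(x)=P_\ell\,g(x)+o(1)\le\E_x\|\tilde A^{(\ell)}-\tilde A\|_N^2+o(1)\le4\eps^2+o(1).
\]
Thus $A$ has two approximations, each with $L^2$ error $O(\eps)$. One is the \emph{deterministic} weight $a_i\deq\E_x\tilde A_i$. The other is $\tilde A^{(t)}$, which depends only on times after $t$.

The first approximation lets us insert the weight $A$ in Lemma~\ref{lem:ibp}, in all martingale identities, and in identities that use the independence or symmetry of the replicas. It also gives $\bE[A(M_t-M_s)^2]\le(t-s)\,\bE A$ for $A\ge0$, on replacing $a_i$ by its positive part. The second approximation lets us insert $A$ in Lemma~\ref{lem:fdt}(2). Taking $B=I$ there, we obtain for continuous $\theta$ and $t\le T$,
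\begin{equation}\label{eq:FDT}
\bE\Bigl[A\,\varphi(\sigma_t,h_t)\int_0^T\theta\,\d M\Bigr]=\int_0^t\theta(s)\,\partial_s\bE[A\,\varphi(\sigma_t,h_t)\,\sigma_s]\,\d s .
\end{equation}

\paragraph{Step 3: TAP equations.} Write $\varphi_t\deq\varphi(\sigma_t,h_t)$ and $\psi(t)\deq\bE[A\varphi_t\sigma_0]$. Apply Lemma~\ref{lem:ibp} with $T=t$, $U=A\varphi_t$ and $V=M_t$. By~\eqref{eq:FDT}, $k_V^1(s)\to1-c(s)$, while $k_V^2=0$ and $\Resp_V=0$. Lemma~\ref{lem:fdt}(2) with $B=W$ lets us replace $\beta WM_t$ by $h(X_t)-h(X_0)$. Using~\eqref{eq:FDT} once more,
\[
\bE[A\varphi_t\,(h_t-h_0)]=\beta^2(1-c(t))\,\bE[A\,\partial_h\varphi_0]-\beta^2\int_0^t(1-c(s))\,\psi'(t-s)\,\d s .
\]
Integrate against $ze^{-zt}\,\d t$. With hats denoting Laplace transforms, the right-hand side becomes
\[
\beta^2\bigl(1-z\hat c(z)\bigr)\bigl(\bE[A\,\partial_h\varphi_0]+\psi(0)-z\hat\psi(z)\bigr).
\]
As $z\downarrow0$, the ergodic theorem gives $z\hat c(z)\to q$ and $z\hat\psi(z)\to\bE[A\varphi_0m]$, and the left-hand side tends to $\bE[A\varphi_0(h_0-\bar h)]$. With $\kappa\deq\beta^2(1-q)$ and $\alpha\deq\bar h-\kappa m$, we obtain
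\[
\bE[A\varphi_0\,(h_0-\alpha-\kappa\sigma_0)]=\kappa\,\bE[A\,\partial_h\varphi_0].
\]
For our trigonometric $\varphi$, this is the differential equation of a Gaussian characteristic function. Hence, given $\cI$ and $\sigma_0$, the field $h_0$ has law $\mathcal N(\alpha+\kappa\sigma_0,\kappa)$.

Since $X_t-\int_0^t(\tau(X_s)-X_s)\,\d s$ is a martingale, stationarity gives $m=\bE[\tanh h_0\mid\cI]$. So $m$ is a fixed point of
\[
\mu\mapsto\sum_{s=\pm1}\frac{1+s\mu}2\,\E_Z\tanh(\alpha+\kappa s+\sqrt\kappa\,Z).
\]
This map is affine with slope in $[0,1)$, so its fixed point is unique. If $\kappa=0$, the fixed point is $\tanh\alpha$. If $\kappa>0$ and $\mu=\tanh\alpha$, the joint density of spin and field is proportional to $\exp(sh-(h-\alpha)^2/(2\kappa))$. The spin then has conditional mean $\tanh h$, so $\mu$ is again the fixed point. Thus $m=\tanh\alpha$.

\paragraph{Step 4: The cavity field.} Put
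\[
r_A(t)\deq-\frac{\d}{\d t}\bE[A\sigma_0\sigma_t],\qquad\Gamma(s,t)\deq\bE[\sigma_s\,\delta\sigma_t]=\tfrac12\,\bE[\delta\sigma_s\,\delta\sigma_t].
\]
Apply Lemma~\ref{lem:ibp} with $V=\delta X_t$. Then $k_V\to(\Gamma(\cdot,t),-\Gamma(\cdot,t))$, and by~\eqref{eq:FDT}, $\Resp_V[\theta]\to\int_0^t(\theta^1-\theta^2)(u)\,r_1(t-u)\,\d u$. We absorb this response by defining
\[
\eta_t\deq\frac{\delta h_t}\beta-\beta\int_0^tr_1(t-u)\,\delta\sigma_u\,\d u .
\]
For $s,t\le T$, let $\Upsilon_t\deq\int_0^T\Gamma(u,t)\,\d(\delta M_u)$. The last three choices of $U$ in the lemma give
\begin{align*}
\bE[A\,\delta\sigma_s\,\eta_t]&=\beta\,\bE[A\,\delta\sigma_s\,\Upsilon_t]=2\beta\int_0^s\Gamma(u,t)\,r_A(s-u)\,\d u,\\
\bE[A\,\delta h_s\,\eta_t]&=\beta\,\bE[A\,\delta h_s\,\Upsilon_t]+2\beta\,\Gamma(s,t)\,\bE A,\\
\bE[A\,\delta M_s\,\eta_t]&=0 .
\end{align*}
By linearity, the first two identities imply $\bE[A\eta_s\eta_t]=\beta\,\bE[A\eta_s\Upsilon_t]+2\Gamma(s,t)\,\bE A$. The third shows that $\bE[A\eta_s\Upsilon_t]=0$. Hence
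\[
\bE[A\eta_s\eta_t]=\bE A\cdot\bE[\delta\sigma_s\,\delta\sigma_t].
\]

\paragraph{Step 5: Plefka's condition.} Fix $z>0$ and define
\[
v\deq\int_0^\infty e^{-zt}\delta\sigma_t\,\d t,\qquad\eta\deq\int_0^\infty e^{-zt}\eta_t\,\d t,\qquad\mu\deq\int_0^\infty e^{-zt}\,\d(\delta M_t).
\]
Also set $R_z\deq1-z\int_0^\infty e^{-zt}\,\bE[\sigma_0\sigma_t\mid\cI]\,\d t$, so that $\hat r_A(z)=\bE[AR_z]$. Taking Laplace transforms in Step 4 and in~\eqref{eq:FDT} yields
\begin{gather*}
\bE[Av\eta]=\beta\,\bE[AR_z]\,\bE v^2,\qquad\bE[A\eta^2]=\bE A\,\bE v^2,\qquad\bE[A\eta\mu]=0,\\
\bE[Av\mu]=\bE[AR_z]/z,\qquad\bE[A^2\mu^2]\le\bE A^2/z .
\end{gather*}
Use these with $A=R_z$ and $A=R_z^2$ to expand $\bE\bigl(v-R_z(\beta\eta+\mu)\bigr)^2\ge0$. The result is
\begin{equation}\label{eq:bessel}
\bigl(1-\beta^2\,\bE R_z^2\bigr)\,\bE v^2\ \ge\ \bE R_z^2/z .
\end{equation}
This forces $\beta^2\,\bE R_z^2<1$. Since $R_z\to1-m^2$ in $L^2$ as $z\downarrow0$, Plefka's condition follows.

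\paragraph{Step 6: Slow relaxation.} Let $f\deq\int_0^\infty e^{-zt}(\sigma_t-m)\,\d t$ and $H(z)\deq\int_0^\infty e^{-zt}(c(t)-q)\,\d t$. By stationarity,
\[
1-m^2-R_z=z^2\,\bE[f^2\mid\cI]\ge0,\qquad\bE f^2=H(z)/z .
\]
Define $f'$ in the same way from $\sigma'$, with the same $m$. By Step 2, $m$ is approximated by deterministic weights, and the replicas are i.i.d.\ at each site. So $\bE[ff']\ge0$, and $\bE v^2=\bE(f-f')^2\le2H(z)/z$.

If $\beta^2\,\bE(1-m^2)^2=1$, then
\[
1-\beta^2\,\bE R_z^2\le2\beta^2\,\bE[1-m^2-R_z]=2\beta^2zH(z).
\]
Now~\eqref{eq:bessel} gives $4\beta^2zH(z)^2\ge\bE R_z^2\to\beta^{-2}$, which is~\eqref{eq:slow}.\qed

\subsection{Proof of Corollary~\ref{cor:alg}}\label{app:cor}

Suppose that the claim fails. Then there are dimensions $N_n\uparrow\infty$ and initializations for which it fails with $T=L=n$. Extract a limit state.

The quantities $\Res(m^\ell)$ and $\Pl(m^\ell)$ are weakly continuous functions of the empirical law of $(m^\ell,h(m^\ell))$. Riemann sums of mesh $\Delta$ approximate this pair within $O(\sqrt\Delta)$. So for fixed $\ell$, both quantities converge in distribution to their counterparts under $\Lambda$. By Theorem~\ref{thm:tap}, these counterparts tend almost surely to $0$ and to a number at most $1$ as $\ell\to\infty$. Some fixed $\ell$ therefore succeeds with probability greater than $1-\eps$ for all large $n$ in the subsequence, a contradiction.\qed

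\section{Proofs for a random initialization}

\subsection{Proof of Theorem~\ref{thm:converse}}\label{app:converse}

We follow the output along a path of correlated instances. This device comes from the literature on the overlap gap property; see~\cite{CGPR,HS}. In this proof, $\|\cdot\|$ is the $L^2$ norm of a scalar random variable, and constants depend only on $\beta$ and $\gamma$.

Use the state evolution variables of Appendix~\ref{app:se} with $p=1$. Write $m=u_n$, $O=O_n$, and $Z_u\deq\sum_kc_kZ_k$ for $u=\sum_kc_ku_k$. Set
\[
D\deq1-m^2,\qquad y\deq O-\beta(1-q)\,m,\qquad\alpha\deq b+\beta Z_m+\beta y .
\]
Then $\E D=1-q$, and the hypotheses say that $\|m-\tanh\alpha\|\le\eps$ and $\beta^2\,\E D^2\le1-\gamma$. Since $Z_m\sim\mathcal N(0,q)$, it suffices to show that $\|y\|\le C\sqrt\eps$.

\paragraph{Two correlated runs.} For $\rho\in[0,1]$, run the method with the same seeds on the two matrices $\sqrt\rho\,W^{(3)}+\sqrt{1-\rho}\,W^{(j)}$, $j=1,2$. By state evolution, the limiting iterates $u_k$ and $u_k'$ are the same functions of $(\xi,Z)$ and $(\xi,Z')$ as for a single run. The pair $(Z,Z')$ is jointly Gaussian and independent of $\xi$, with
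\[
\E Z_kZ'_l=\rho\,\E u_ku'_l .
\]
By induction on $k$, these covariances are continuous in $\rho$, and the two runs coincide at $\rho=1$. Moreover, $(\E u_ku'_l)_{k,l}$ is symmetric and positive semidefinite. This also follows by induction: a Gaussian pair with such a cross-covariance is conditionally i.i.d.\ given a common component.

Let $\Delta$ denote the difference between the two runs, and let $\zeta\deq\sqrt{2(1-\rho)}$. Since $0\le\E uu'\le\|u\|^2$ for every linear combination $u$ of the iterates,
\begin{equation}\label{eq:iso}
\max\{\|\Delta u\|,\ \zeta\|u\|\}\le\|\Delta Z_u\|\le\|\Delta u\|+\zeta\|u\| .
\end{equation}
Put $r\deq\|\Delta m\|$. Let $\tilde D\in[0,1]$ be the average of $\sech^2$ on the segment between $\alpha$ and $\alpha'$. Then
\begin{equation}\label{eq:secant}
\|\Delta m-\beta\tilde D\,(\Delta Z_m+\Delta y)\|\le2\eps .
\end{equation}
Since $|\tilde D-\sech^2\alpha|\le2\,|\tanh\alpha-\tanh\alpha'|$, we also have $\|\tilde D-D\|\le2r+6\eps$.

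\paragraph{Decoupling.} We claim that for $k\in\{1,2\}$ and linear functions $G_1,G_2$ of $Z-Z'$,
\begin{equation}\label{eq:decouple}
\bigl|\E[\tilde D^kG_1G_2]-\E D^k\,\E[G_1G_2]\bigr|\le C(r+\eps)\,\|G_1\|\,\|G_2\| .
\end{equation}
As $\|G_1G_2\|\le\sqrt3\,\|G_1\|\|G_2\|$, we may replace $\tilde D^k$ by $D^k$, and then by $F(Z)\deq\E[D^k\mid Z]$. The vector $S\deq Z+Z'$ is independent of $Z-Z'$. So it remains to bound $\|F(Z)-\E[F(Z)\mid S]\|$.

Choose coordinates in which $Z$ is standard and its cross-covariance with $Z'$ is diagonal, with entries $t_j\in[0,1]$. Expanding $F$ in orthonormal Hermite polynomials,
\begin{align*}
\|F(Z)-\E[F(Z)\mid S]\|^2&=\sum_{\mathbf n}\hat F_{\mathbf n}^2\Bigl(1-\prod_j\Bigl(\frac{1+t_j}2\Bigr)^{n_j}\Bigr)\\
&\le\sum_{\mathbf n}\hat F_{\mathbf n}^2\Bigl(1-\prod_jt_j^{n_j}\Bigr)=\frac12\,\|F(Z)-F(Z')\|^2\le8r^2 .
\end{align*}
The last step uses Jensen's inequality and $|\Delta(D^k)|\le4|\Delta m|$. This proves~\eqref{eq:decouple}.

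\paragraph{Contraction.} Suppose that $r,\eps\le r_0$ for a small constant $r_0$. By~\eqref{eq:decouple} with $k=2$,
\begin{equation}\label{eq:contract}
\beta\,\|\tilde DG\|\le(1-\gamma/4)\,\|G\|
\end{equation}
for every linear function $G$ of $Z-Z'$. Take $G\deq\Delta Z_y$ and $s\deq\|G\|$. Gaussian integration by parts and the definition of $O$ give
\[
\E[\Delta m\,G]=\E[\Delta Z_O\,G]=s^2+\beta(1-q)\,\E[\Delta Z_m\,G].
\]
By~\eqref{eq:iso}, $\|\Delta y\|\le s$ and $\|\Delta Z_m\|\le r+\zeta$. So~\eqref{eq:secant}, \eqref{eq:decouple} with $k=1$, and~\eqref{eq:contract} give
\[
\E[\Delta m\,G]\le\beta(1-q)\,\E[\Delta Z_m\,G]+C(r+\eps)(r+\zeta)\,s+(1-\gamma/4)\,s^2+2\eps s .
\]
Comparing the last two displays,
\begin{equation}\label{eq:s}
s\le C(r+\eps)(r+\zeta)+C\eps .
\end{equation}
From~\eqref{eq:secant} and~\eqref{eq:contract} we also get $r\le(1-\gamma/4)(r+\zeta)+\beta s+2\eps$. Substitute~\eqref{eq:s} and decrease $r_0$ if necessary. We find that $r,\eps\le r_0$ implies $r\le C_1(\zeta+\eps)$.

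Choose $\eps_0\le\min\{r_0,1\}$ with $C_1(\sqrt{\eps_0}+\eps_0)<r_0$. The distance $r$ is continuous in $\zeta$ and vanishes at $\zeta=0$, so it cannot reach $r_0$ while $\zeta\le\sqrt\eps$. At $\zeta=\sqrt\eps$ we thus have $r\le2C_1\sqrt\eps$. Then~\eqref{eq:iso} and~\eqref{eq:s} give $\sqrt\eps\,\|y\|\le s\le C\eps$.\qed

\subsection{Proof of Lemma~\ref{lem:approx}}\label{app:approx}

The empirical laws in question have bounded second moments, so they lie in a fixed weakly compact set. It therefore suffices to match, to any given accuracy, finitely many observables $F=\ip u{\mathbf 1}_N$ with $u$ elementary.

Take a grid of mesh $\Delta$ that contains $0,t_1,\dots,t_k$. Let $\tilde X$ be the dynamics whose fields are frozen on each grid interval. By Lemmas~\ref{lem:multi} and~\ref{lem:reg},
\[
|\E_xF(\tilde X)-\E_xF(X)|\le C\sqrt\Delta .
\]
Along the grid, $\tilde X$ evolves by
\[
x_i\leftarrow(1-\epsilon_i)\,x_i+\epsilon_i\operatorname{sign}(\tau_i(x)-\upsilon_i),
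\]
with fresh independent Bernoulli variables $\epsilon_i$ and uniform variables $\upsilon_i\in[-1,1]$.

Generate these variables and $X_0$ from Gaussian seeds, and smooth each step function on a scale $\lambda$. This gives a first-order method with iterates $Y$ in $[-1,1]^N$. Since $\upsilon_i$ has bounded density, the root mean square distance $e_l$ to $\tilde X$ after $l$ steps satisfies $e_0^2\le C\lambda$ and $e_{l+1}^2\le C(e_l+\lambda)$. For fixed $\Delta$ there are finitely many steps, so these distances vanish as $\lambda\to0$.

Thus $\E[F(X)\mid W,X_0]$ and $\E[F(Y)\mid W,X_0]$ can be made arbitrarily close, with probability tending to one. Finally, $F(X)$ concentrates around its conditional mean by Lemma~\ref{lem:reg}, and $F(Y)$ converges to a constant by state evolution.\qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

Fix a rational $\gamma\in(0,\frac12)$, with constants $C_0,\eps_0$ from Theorem~\ref{thm:converse}. Fix also a rational $\eps\in(0,\eps_0]$ and an integer $\ell\ge1$. Let $\mathcal B_t$ be the event that $u\deq\frac1\ell\int_t^{t+\ell}X_s\,\d s$ satisfies
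\begin{equation}\label{eq:bad}
\Res(u)<\frac\eps2,\qquad\Pl(u)<1-2\gamma,\qquad W_2\bigl(\text{empirical law of }u,\ \nu_{\|u\|_N^2}\bigr)>2C_0\sqrt\eps .
\end{equation}
The three quantities are weakly continuous in the empirical law of $(u,h(u))$, which ranges over a compact set. Approximate $u$ by a Riemann sum and apply Lemma~\ref{lem:approx}. With probability tending to one, the three quantities are then arbitrarily close to their limits for some first-order method. By Theorem~\ref{thm:converse}, $\Pr(\mathcal B_t)\to0$ for every fixed $t$.

Dominated convergence and a diagonal argument give $T_N^*\to\infty$ such that $\int_0^{T_N^*}\Pr(\mathcal B_t)\,\d t\to0$ for all $(\gamma,\eps,\ell)$. Hence $\Pr(\mathcal B_J)\to0$ whenever $1\le T_N\le T_N^*$. The conditions~\eqref{eq:bad} are open. So almost surely, a limit state satisfies their analogue for no triple $(\gamma,\eps,\ell)$.

By Theorem~\ref{thm:tap}, $\beta^2\,\bE(1-m^2)^2\le1$. Suppose that the inequality is strict, and choose $\gamma$ with $\beta^2\,\bE(1-m^2)^2<1-2\gamma$. By the TAP equations in Theorem~\ref{thm:tap}, for each $\eps$ the first two conditions in~\eqref{eq:bad} hold for all large $\ell$. The third must then fail. Letting $\ell\to\infty$ and then $\eps\to0$ shows that $m\sim\nu_q$. Since $q=\bE m^2$ and $\beta^2\,\bE(1-m^2)^2<1$, this $q$ satisfies~\eqref{eq:RS}.

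In the glassy region no such $q$ exists. Therefore~\eqref{eq:marginal} holds, and~\eqref{eq:slow} follows from Theorem~\ref{thm:tap}.\qed

\end{document}
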